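\documentclass[leqno,12pt]{amsart}

\usepackage{amssymb}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cSM}{c^{\mathrm{SM}}}
\newcommand{\Dt}{\tilde{D}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\HomW}{\mathcal{H}om^W}
\newcommand{\K}{\mathcal{K}}
\newcommand{\KGL}{\operatorname{KGL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Mt}{\tilde{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\slope}{\operatorname{sl}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
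\newcommand{\Z}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Top logarithmic Chern classes of moduli of bundles]
{Vanishing of top logarithmic Chern classes \\
of moduli spaces of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $X$ be a connected projective nodal curve of arithmetic genus
$g\geq 1$. Fix a rank $r$, a degree $d$ and a polarization for which
all semistable sheaves are stable. The moduli space of stable vector
bundles on $X$ is the complement of a normal crossing divisor $\Dt$ in
a smooth space $\Mt$, where the gluing map at each node may degenerate
in Kausz's compactification $\KGL_r$ of $\GL_r$
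(Definition \ref{def M}). We prove that in rational cohomology
\begin{equation}
\label{first}
c_i(\Omega^1_{\Mt}(\log\Dt))=0
\quad\text{for $i>r(r-1)(g-1)$.}
\end{equation}

We also find what replaces this statement when rank and degree have a
common factor. Let $X$ be smooth of genus $g\geq2$, and let $M(r,d)$ be
the moduli space of semistable bundles, which in general is singular.
The logarithmic Chern classes of a resolution define homology classes
$s_j(r,d)\in H_{2j}(M(r,d))$, the Chern--Schwartz--MacPherson classes
of the stable locus. They need not vanish in the range corresponding to
\eqref{first}. We prove instead that
\begin{equation}
\label{second}
\sum_{k\,\mid\,\gcd(r,d)}\frac{1}{k^2}\,\psi_{k*}\,s_j(r/k,d/k)=0
\quad\text{for $j\leq r(g-1)$,}
\end{equation}
where $\psi_k(E)=E^{\oplus k}$.

For a smooth curve and coprime $r$ and $d$, both formulas reduce to the
Newstead--Ramanan conjecture in rank $r$ (cf.\ \cite{EK}). Gieseker
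\cite{G} proved it in rank two by degenerating to an irreducible curve
$X$ with one node. In that situation $\Mt$ is the normalization of the
special fiber of a family of moduli spaces, and it is birational to a
$\KGL_r$-fibration $M'$ over a moduli space in genus $g-1$. The
vanishing has to be carried
\begin{enumerate}
\item[(a)] from genus $g-1$ to $M'$,
\item[(b)] from $M'$ to $\Mt$,
\item[(c)] from $\Mt$ to the smooth fibers.
\end{enumerate}
Step (c) goes back to Gieseker. Brion and Kausz \cite{BK} settled step
(a) in every rank by their vanishing theorem for regular embeddings,
and they singled out (b) as the hard step. It was known for $r=2$.
For $r=3$, Kiem and Li \cite{KL} obtained it with the bound $6g-5$ in
place of $6g-6$.

Teleman and Woodward (\cite{TW}, Theorem 7.1) then proved the conjecture
by a different route. Their index formula gives the vanishing for every
reductive group, when the curve is smooth and the moduli space is a
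compact orbifold. The new cases of \eqref{first} and \eqref{second} are
those of a singular curve and of strictly semistable bundles. In
particular, \eqref{first} is the conclusion of step (b) in every rank.
We do not use \cite{TW}, so the proof also completes Gieseker's
induction. We treat only vector bundles and rational coefficients.

The proof of \eqref{first} involves no computation with flips. Like
Kiem and Li, we vary the weight of Bhosle's generalized parabolic
bundles \cite{Bh}. An auxiliary complete flag, a device familiar from
Mochizuki's work \cite{Moc}, makes all walls simple. At a wall, the
argument of Atiyah and Bott \cite{AB} shows that a cohomology class is
determined by its restrictions to one side of the wall and to the
fixed loci of a one-parameter group. There are two main points. The
\emph{equivariant} vanishing of Brion and Kausz is inherited by these
fixed loci. Moreover, the moving part of the logarithmic tangent
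complex is a vector bundle there, so it raises the degree of the total
Chern class by at most its rank. This allows an induction on the rank
in which no degree is lost.

For \eqref{second} we push forward the Chern classes of a parabolic
moduli space. Fibers of such maps were used to compute intersection
cohomology by Mozgovoy and Reineke \cite{MR} and by Felisetti, Szenes
and Trapeznikova \cite{FST}. The recursion for their Euler numbers is
of the kind found by Reineke \cite{R}, and the weights $1/k^2$ are
those of the multiple cover formula of Joyce and Song \cite{JS}.
For Newstead's other conjecture, on Pontryagin classes, a proof by
wall-crossing has been given by Moreira \cite{Mor}.

\section{Definitions and statement of the theorems}

We work over $\C$, and all homology and cohomology groups have rational
coefficients. The cohomology of a quotient stack $[Y/G]$ is $H^*_G(Y)$.

\begin{definition}
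Let $T$ be a perfect complex of constant rank on a stack and let $z$ be
an integer. We say that $T$ has \emph{defect} $\geq z$ if
$$
c_i(T)=0\quad\text{for all $i>\rk(T)-z$.}
$$
\end{definition}

A lower bound for the defect is preserved by pull-back, and such bounds
add up in exact triangles. A vector bundle has defect $\geq0$.

\begin{example}
\label{kgl}
The variety $\KGL_r$ of \cite{K1} is a smooth projective
$\GL_r\times\GL_r$-equivariant compactification of $\GL_r$ with normal
crossing boundary $D$. The map which sends an isomorphism to its graph
extends to an equivariant morphism from $\KGL_r$ to the Grassmannian of
$r$-planes in $\C^r\oplus\C^r$. The theorem of Brion and Kausz
(\cite{BK}, Example 2.3 and Corollary 2.5) says that
$T_{\KGL_r}(-\log D)$ has defect $\geq r$ on
$[\KGL_r/\GL_r\times\GL_r]$.
\end{example}

Let $X$ be a connected projective curve with $\delta\geq0$ nodes and no
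other singularities. Let $\nu:C\to X$ be its normalization. We write
$C_v$ for the components of $C$ and $g_v$ for their genera, so that
$g-1=\sum_v(g_v-1)+\delta$. The two points above a node $b$ are $p_b$
and $q_b$. For a vector bundle $E$ on $C$ we put
$E_b=E_{p_b}\oplus E_{q_b}$.

A \emph{polarization} is a family of real numbers $\theta_v$. It
defines stability of torsion-free sheaves on $X$ by means of the slope
$(\chi(\F)+\sum_v\theta_vr_v)/\sum_vr_v$, where $(r_v)$ is the
multirank of $\F$. We assume that every semistable sheaf of uniform
rank $r$ and degree $d$ is stable. If $X$ is irreducible and $r,d$ are
coprime, this is automatic.

\begin{definition}
\label{def M}
Let $\K$ be the stack of vector bundles $E$ of rank $r$ and total
degree $d$ on $C$, together with a point of $\KGL(E_{p_b},E_{q_b})$ for
each node $b$. By Example \ref{kgl} these points determine subspaces
$K_b\subset E_b$, and hence a torsion-free sheaf
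$$
\F=\ker\Bigl(\nu_*E\to\bigoplus_bE_b/K_b\Bigr)
$$
of rank $r$ and degree $d$. The open substack $\K^s$ where $\F$ is
stable is a $\Gm$-gerbe over a smooth algebraic space $\Mt$. We denote
by $\Dt\subset\Mt$ the normal crossing divisor induced by the
boundaries of the $\delta$ copies of $\KGL_r$.
\end{definition}

This gerbe, like the others that occur below, carries a line bundle of
nonzero weight, namely the determinant of a fiber of $E$. By the
Leray--Hirsch theorem, pull-back to the gerbe is injective on
cohomology. The tangent complex of the gerbe differs from the tangent
bundle of the base by a trivial line bundle. Thus we may test the
vanishing of Chern classes on either of them.

\begin{example}
\label{gieseker}
If $X$ is smooth, then $\Mt=M(r,d)$ and $\Dt$ is empty.

Let $X$ be irreducible of genus $g\geq2$ with one node, and let $r,d$
be coprime. Choose a smoothing of $X$ over a smooth curve $B$, with
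nonsingular total space. By \cite{G} and \cite{NS}, the moduli spaces
of the smooth fibers extend to a flat projective family $M_B\to B$ with
nonsingular total space, whose special fiber $M(X)$ is a normal
crossing divisor. It parametrizes the Gieseker bundles whose direct
image on $X$ is stable. By \cite{K2}, the stack $\K$ is the
normalization of the stack of Gieseker bundles, and the direct image is
the sheaf $\F$. Hence $\Mt$ is the normalization of $M(X)$, and $\Dt$
is the preimage of the singular locus.
\end{example}

Our first theorem is formula \eqref{first}.

\begin{theorem}
\label{thm1}
Let $X$ be a connected projective nodal curve of arithmetic genus
$g\geq1$, with $r$, $d$ and $\theta$ as above. Then the rational Chern
classes of $\Omega^1_{\Mt}(\log\Dt)$ vanish in degrees larger than
$r(r-1)(g-1)$.
\end{theorem}

We prove it in Section \ref{nodal}. The next corollary contains step
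(c). Its proof uses the theorem only for the one-nodal curve $X$, which
will matter in the induction.

\begin{corollary}
\label{cor1}
In the situation of Example \ref{gieseker}, the Chern classes of
$\Omega^1_{M_B/B}(\log M(X))$ of degree larger than $r(r-1)(g-1)$ vanish
on the singular fiber $M(X)$. The Chern classes of $M(r,d)$ vanish in
the same range for every smooth curve of genus $g$.
\end{corollary}

\begin{proof}
Locally $M_B\to B$ is given by $z_1\cdots z_k$. Eliminating $dz_1/z_1$
on the branch $z_1=0$ identifies the pull-back of our bundle to $\Mt$
with $\Omega^1_{\Mt}(\log\Dt)$.

A vector bundle on the projective variety $M(X)$ is induced from the
product $Z$ of a Grassmannian and a projective space. By \cite{D},
8.2.7, the maps from $H^*(Z)$ to $H^*(M(X))$ and to $H^*(\Mt)$ have the
same kernel. This proves the first assertion. By properness the classes
vanish on the nearby fibers as well. The second assertion follows,
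since the spaces $M(r,d)$ for all smooth curves of genus $g$ are
deformations of one another.
\end{proof}

We turn to arbitrary rank and degree. For a rational valued
constructible function $f$ on a projective variety $Z$, let
$\cSM_j(f)\in H_{2j}(Z)$ be its Chern--Schwartz--MacPherson classes
\cite{Ma}. They are linear in $f$. They commute with direct images,
which are defined on functions by Euler numbers of fibers. For smooth
$Z$ one has $\cSM(\one_Z)=c(T_Z)\cap[Z]$. It follows by resolution of
singularities that they commute with exterior products. If $Z$ is
smooth and $D$ has strict normal crossings, then
$\cSM(\one_{Z\setminus D})=c(T_Z(-\log D))\cap[Z]$ by \cite{Al}.
We write $\ord(f)$ for the least $j$ with $\cSM_j(f)\neq0$, or $\infty$
if there is none.

\begin{definition}
\label{def eps}
Fix a smooth connected projective curve of genus $g\geq2$ and coprime
integers $r_0\geq1$ and $d_0$. Let $M_m=M(mr_0,md_0)$, with stable locus
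$M^s_m$, and let $M_0$ be a point. Let $\psi_k:M_m\to M_{km}$ be the
morphism $E\mapsto E^{\oplus k}$. For $m\geq1$ we put
$$
\epsilon_m=\sum_{k\mid m}\frac1{k^2}\,\psi_{k*}\one_{M^s_{m/k}}.
$$
\end{definition}

Thus $\epsilon_m$ has the value $1/k^2$ at a sum of $k$ copies of one
stable bundle, and it is zero at all other points. Our second theorem
is formula \eqref{second}.

\begin{theorem}
\label{thm2}
For every $m\geq1$ we have $\ord(\epsilon_m)>mr_0(g-1)$.
\end{theorem}

The proof occupies Section \ref{degree}. To draw consequences, choose a
variable $t_E$ for each stable bundle $E$ of slope $d_0/r_0$, and
attach the monomial $\prod t_{E_i}^{m_i}$ to the point
$\bigoplus E_i^{\oplus m_i}$. Functions on $\coprod_mM_m$ then become
formal power series. The product of two series is the direct image of
their exterior product under the finite morphisms
$\oplus:M_m\times M_{m'}\to M_{m+m'}$. For constructible functions we
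therefore have
\begin{equation}
\label{ord}
\ord(ff')\geq\ord(f)+\ord(f'),
\qquad
\ord(\psi_{k*}f)\geq\ord(f).
\end{equation}
We denote by $\mu$ and $\varphi$ the functions of M\"obius and Euler.

\begin{corollary}
\label{cor2}
Let $m=\gcd(r,d)$, let $m^*$ be the product of the primes dividing $m$,
and let $M=M(r,d)$.
\begin{enumerate}
\item[(i)]
We have $\ord(\one_M)>r(g-1)/m$ and $\ord(\one_{M^s})>r(g-1)/m^*$.
\item[(ii)]
If $r$ divides $d$ and $J=M(1,d/r)$, then
$$
\cSM_g(\one_M)=\frac{\varphi(r)}{r^2}\,\psi_{r*}[J],
\qquad
\cSM_g(\one_{M^s})=\frac{\mu(r)}{r^2}\,\psi_{r*}[J].
$$
\item[(iii)]
If $r$ divides $d$, the moduli spaces of semistable and of stable
bundles with fixed determinant have Euler numbers
$\varphi(r)r^{2g-2}$ and $\mu(r)r^{2g-2}$. Otherwise both Euler numbers
are zero.
\end{enumerate}
\end{corollary}

\begin{proof}
M\"obius inversion gives
$\one_{M^s_m}=\sum_{k\mid m}\mu(k)k^{-2}\psi_{k*}\epsilon_{m/k}$. Since
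$\sum_{l\mid k}\mu(l)/l=\varphi(k)/k$, we obtain
$$
\sum_{n\geq0}\one_{M_n}=\prod_E\frac1{1-t_E}
=\exp\sum_{k,n\geq1}\frac1k\,\psi_{k*}\one_{M^s_n}
=\exp\sum_{k,n\geq1}\frac{\varphi(k)}{k^2}\,\psi_{k*}\epsilon_n .
$$
Now (i) follows from Theorem \ref{thm2} and \eqref{ord}. If $r_0=1$,
then in both expansions every term on $M_r$ has order larger than $g$,
except the multiple of $\psi_{r*}\epsilon_1=\psi_{r*}\one_J$. This
proves (ii). For (iii), take the direct image of $\cSM_g$ under the
determinant morphism. Its fibers are all isomorphic, and
$\det\circ\,\psi_r$ has degree $r^{2g}$. If $r_0\geq2$, use (i) and
$g\leq r_0(g-1)$.
\end{proof}

Part (ii) shows that the Newstead--Ramanan vanishing fails, in general,
without the correction terms of \eqref{second}. Part (iii) provides a
check. For $g=r=2$ and $d=0$ it gives $4$ and $-4$, the Euler numbers
of $\mathbb{P}^3$ and of the complement of a Kummer surface.

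\section{Proof of the theorem on nodal curves}
\label{nodal}

The induction on the rank forces us to enlarge the class of objects.
Choose a point $x_v\in C_v$ on each component, different from all $p_b$
and $q_b$. Let $\Lambda$ be the set of pairs $(v,k)$ with
$1\leq k\leq r$. For $I\subseteq\Lambda$, let $r_v(I)$ be the number of
elements of $I$ with first entry $v$.

\begin{definition}
An \emph{$I$-bundle} is a vector bundle $E$ on $C$, of rank $r_v(I)$ on
$C_v$, together with filtrations
$$
0=W_{v,0}\subseteq W_{v,1}\subseteq\dots\subseteq W_{v,r}=E_{x_v}
$$
such that $W_{v,k}/W_{v,k-1}$ has dimension one for $(v,k)\in I$ and is
zero otherwise. We call $I$ the set of \emph{labels} of $E$. A
\emph{decorated $I$-bundle} has in addition a subspace
$K_b\subseteq E_b$, of any dimension, for every node $b$. A
\emph{morphism} of decorated bundles, possibly with different labels,
is a homomorphism which respects all $W_{v,k}$ and all $K_b$.
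\end{definition}

A subbundle $E'\subseteq E$ is decorated by taking intersections, and
the quotient $E/E'$ by taking images. Their sets of labels form a
partition of $I$.

For $\tau=(\alpha,w)\in\R\times\R^\Lambda$ put $w(I)=\sum_{i\in I}w_i$
and
$$
\chi_\tau(E)=\chi(E)-\alpha\sum_b\codim K_b+w(I),
\qquad
\slope_\tau(E)=\frac{\chi_\tau(E)}{|I|}.
$$
Then $\chi_\tau(E)=\chi_\tau(E')+\chi_\tau(E/E')$. We define
$\tau$-stability and $\tau$-semistability by comparing the slope of $E$
with the slopes of its nonzero proper subbundles. A \emph{parameter} is
a point $\tau$ of the open convex set
$$
0<\alpha<1,\qquad w_{v,1}>\dots>w_{v,r}>w_{v,1}-1 .
$$

\begin{proposition}
\label{schur}
Let $\tau$ be a parameter and let $f:A\to A'$ be a morphism of
decorated bundles.
\begin{enumerate}
\item[(i)]
If $f$ is bijective at the generic points of $C$, then
$\chi_\tau(A)\leq\chi_\tau(A')$, with equality only if $f$ is an
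isomorphism of decorated bundles.
\item[(ii)]
If $A$ and $A'$ are $\tau$-stable of equal slope and have different
sets of labels, then $f=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\kappa_x$ be the dimension of the kernel of $f$ on the fiber
at $x$. Then $\chi(A')-\chi(A)\geq\sum_x\kappa_x$, and
\begin{align*}
\dim K_b(A)&\leq\dim K_b(A')+\kappa_{p_b}+\kappa_{q_b},\\
\dim W_{v,k}(A)&\leq\dim W_{v,k}(A')+\kappa_{x_v}.
\end{align*}
The contribution of $C_v$ to $w(I)$ is
$$
w_{v,r}\,r_v(I)+\sum_{k<r}(w_{v,k}-w_{v,k+1})\dim W_{v,k}.
$$
The coefficients in this sum are positive and add up to less than $1$,
and $0<\alpha<1$. This gives the inequality. In case of equality all
$\kappa_x$ vanish, and corresponding subspaces have equal dimensions.

(ii) Suppose $f\neq0$, and apply (i) to the map from $A/\ker f$ to the
saturation of the image. By stability these bundles are $A$ and $A'$.
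So $f$ is an isomorphism and the labels agree, a contradiction.
\end{proof}

A \emph{wall} is a hyperplane in $\R\times\R^\Lambda$ of the form
$$
\frac{\chi'-\alpha k'+w(I')}{|I'|}=
\frac{\chi''-\alpha k''+w(I'')}{|I''|},
$$
where $I',I''\subset\Lambda$ are disjoint and nonempty, and
$\chi',\chi'',k',k''$ are integers with $0\leq k',k''\leq2r\delta$. The
walls form a locally finite arrangement. A wall determines the pair
$\{I',I''\}$, through the signs of the coefficients of the $w_i$. We
call it an \emph{$I$-wall} if $I'\cup I''\subseteq I$. A parameter is
\emph{$I$-generic} if it lies on no $I$-wall. For such a parameter,
semistable decorated $I$-bundles are stable. By local finiteness, every
$\tau^0\in\R\times\R^\Lambda$ has a neighborhood in which
\begin{equation}
\label{near}
\text{$\tau^0$-stable}\ \Longrightarrow\
\text{$\tau$-stable}\ \Longrightarrow\
\text{$\tau^0$-semistable}.
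\end{equation}

Let $\B_I$ be the smooth stack of $I$-bundles. Its tangent complex is
$R\Gamma(\HomW(E,E))[1]$, where $\HomW$ is the sheaf of homomorphisms
respecting the filtrations. The frames of the fibers at all the points
$p_b,q_b$ form a principal bundle on $\B_I$. Its group $G_I$ is a
product of general linear groups. A decoration is a point of the
associated fibration whose fiber $\Gr_I$ parametrizes the families
$(K_b)$. Thus $\Gr_I$ is a disjoint union of products of Grassmannians.

\begin{definition}
\label{datum}
A \emph{datum} consists of
\begin{enumerate}
\item[(i)]
a partition of $\Lambda$ into nonempty sets $I_1,\dots,I_s$, for which
we put $G=\prod_aG_{I_a}$ and $\B=\prod_a\B_{I_a}$,
\item[(ii)]
a smooth connected projective $G$-variety $Y$ with an equivariant
morphism $Y\to\prod_a\Gr_{I_a}$,
\item[(iii)]
a $G$-linearized vector bundle $V$ on $Y$ with an equivariant
homomorphism $\Lie(G)\otimes\Oo_Y\to V$, whose kernel on the fiber at
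each $y\in Y$ is contained in the Lie algebra of the isotropy group
$G_y$.
\end{enumerate}
Let $\Y\to\B$ be the associated fibration with fiber $Y$. A point of
$\Y$ determines decorated bundles $E_1,\dots,E_s$. We denote by $T$ the
cone of the composite
$$
\bigoplus_aR\Gamma(\HomW(E_a,E_a))\to\Lie(G)\to V
$$
on $\Y$. Here the last two terms stand for the associated bundles, and
the first arrow is evaluation at the points $p_b,q_b$. For parameters
$\tau_1,\dots,\tau_s$, let $\Y(\tau_1,\dots,\tau_s)$ be the open
substack where each $E_a$ is $\tau_a$-stable.
\end{definition}

The complex $T$ is an extension of $T_\B$ by $V$. We always fix the
integers $\chi(E_a)$ and restrict to the corresponding open and closed
part of $\Y$. Semistability bounds from above the slopes of the
subbundles on each $C_v$. Hence the semistable objects form bounded
families, and the stacks below are quotient stacks of finite type.

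Let $(N_\gamma)$ be the following statement: for every smooth connected
projective curve of genus $\gamma$ and every coprime rank $n$ and
degree, the tangent complex of the stack of stable bundles has defect
$\geq n(\gamma-1)$. As this complex has rank $n^2(\gamma-1)$, this is
the Newstead--Ramanan conjecture in genus $\gamma$. Put
$$
z_0=r\sum_v(g_v-1).
$$
We begin with one chamber, where the argument is that of step (a).

\begin{proposition}
\label{start}
Assume $(N_{g_v})$ for all $v$. Consider a datum such that $V$ has
defect $\geq z$ on $[Y/G]$. Then there are $I_a$-generic parameters
$\tau_a$ such that $T$ has defect $\geq z+z_0$ on
$\Y(\tau_1,\dots,\tau_s)$.
\end{proposition}

\begin{proof}
We take each $\tau_a$ close to a point $(0,w)$ and use \eqref{near}.
At such a point stability does not depend on the $K_b$.

Suppose that some $I_a$ involves more than one component of $C$. Choose
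$(0,w)$ on no wall. Every $I_a$-bundle is a nontrivial direct sum, so
none is semistable at $(0,w)$. The stack is then empty and there is
nothing to prove.

Otherwise each $E_a$ lives on a single component $C_v$. Let $n$ be its
rank, and choose $0\leq k<n$ such that $\deg E_a-k$ is prime to $n$.
Let $W$ be the member of codimension $k$ of the flag at $x_v$, and let
$E_a^\flat\subseteq E_a$ be the sheaf of sections with value in $W$.
Choose $w$, with entries $0$ and $1$ and in the closure of the
parameter set, equal to $1$ on the first $n-k$ labels of $E_a$ and to
$0$ on the last $k$. For a subbundle $E'$ we get
$$
\chi_{(0,w)}(E')=\chi(E')+\dim(E'_{x_v}\cap W)
=\chi(E'\cap E_a^\flat)+\rk E'.
$$
Hence $E_a$ is $\tau_a$-stable if and only if $E_a^\flat$ is stable.

A bundle with a complete flag at $x_v$ is the same as a complete
periodic chain of elementary modifications at $x_v$. Shifting the
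chain, we see that $E_a\mapsto E_a^\flat$ is a complete flag bundle over
the stack of vector bundles. By $(N_{g_v})$, the tangent complex of
$\B_{I_a}$ has defect $\geq n(g_v-1)$ on the stable locus. It remains to
add these bounds and the bound for $V$.
\end{proof}

Next we cross a wall. Fix generic parameters $\tau_2,\dots,\tau_s$, and
write $I=I_1$ and $E=E_1$. Let $\tau$ be a parameter on exactly one
$I$-wall, with associated pair $\{I',I''\}$, and let $\tau^\pm$ be
nearby $I$-generic parameters on its two sides. If $I'\cup I''\neq I$,
stability does not change. So we assume $I=I'\cup I''$. Then $\tau$ is
both $I'$-generic and $I''$-generic.

Let $\Y^\pm=\Y(\tau^\pm,\tau_2,\dots,\tau_s)$. Both are open in the
stack $\U\subseteq\Y$ where $E$ is $\tau$-semistable and the other $E_a$
are $\tau_a$-stable. At a point of $\U$, a nonzero proper subbundle of
$E$ with the same $\tau$-slope has labels $I'$ or $I''$. Those of one
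kind destabilize $E$ for $\tau^-$, and those of the other kind do so
for $\tau^+$. We choose the notation so that the first kind has labels
$I'$, and we call these subbundles \emph{critical}. Thus
$\U\setminus\Y^-$ is the locus where a critical subbundle exists.

The splitting $I=I'\cup I''$ defines a Levi subgroup
$L=G_{I'}\times G_{I''}\times\prod_{a\geq2}G_{I_a}$ of $G$. Let
$\lambda:\Gm\to L$ be the central one-parameter subgroup given by the
scalars in $G_{I'}$. Let $Y_1,\dots,Y_l$ be the components of its fixed
locus in $Y$, and write
$$
V|_{Y_j}=V_j\oplus V_j',
$$
where $V_j$ is the part of weight zero. The fixed locus of $\lambda$ in
$\Gr_I$ is $\Gr_{I'}\times\Gr_{I''}$, and $\Lie(L)$ maps to $V_j$.
Therefore $(I',I'',I_2,\dots,I_s;Y_j,V_j)$ is again a datum. Let $T_j$
be its complex. In its stable locus for
$(\tau,\tau,\tau_2,\dots,\tau_s)$, let $\Z_j$ be the open and closed
part where the first two bundles $E',E''$ satisfy
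$$
\slope_\tau(E')=\slope_\tau(E''),\qquad \chi(E')+\chi(E'')=\chi(E).
$$
The direct sum defines a morphism $\Z_j\to\U$.

On the stacks $\Z=\Z_j$ and $\Z=[Y_j/L]$, the group $\lambda$ acts by
central automorphisms of all objects. We recall the lemma of Atiyah and
Bott (\cite{AB}, 13.4): \emph{the top Chern class of a vector bundle on
$\Z$ with only nonzero weights is not a zero divisor}. Indeed, pull-back
along the action $B\Gm\times\Z\to\Z$ is injective, since this map has a
section. It turns the class into a polynomial in the generator of
$H^2(B\Gm)$, whose leading coefficient is the product of the weights.

\begin{proposition}
\label{inject}
The restriction map
$$
H^*(\U)\to H^*(\Y^-)\times\prod_jH^*(\Z_j)
$$
is injective.
\end{proposition}

\begin{proof}
Let $P\subseteq G$ be the parabolic subgroup of nonnegative weights of
$\lambda$, and let $Y_j^+$ be the set of $y$ with
$\lim_{t\to0}\lambda(t)y\in Y_j$. By the theorem of
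Bia{\l}ynicki-Birula \cite{BB}, the $Y_j^+$ are smooth $P$-invariant
locally closed subvarieties which partition $Y$, and $Y_j^+\to Y_j$ is a
bundle of affine spaces. As $Y$ is projective, we can number them so
that each $Y_1^+\cup\dots\cup Y_j^+$ is closed.

Let $\B_P$ be the smooth stack of points of $\B$ together with an exact
sequence $0\to E'\to E\to E''\to0$ of filtered bundles with labels
$I',I,I''$. The principal $G$-bundle has a reduction to $P$ on $\B_P$,
so we can form the associated fibration with fiber $Y_j^+$. It maps to
the stack of the $j$-th datum, by passing to $E'$, $E''$ and the limit
point. Let $\St_j$ be the preimage of $\Z_j$. The limit of $K_b$ under
$\lambda$ is the sum of $K_b\cap E'_b$ and of the image of $K_b$ in
$E''_b$. So the limit point gives $E'$ and $E''$ their induced
decorations.

The morphism $\St_j\to\Z_j$ is composed of a bundle of affine spaces
and of the vector bundle stack $[H^1/H^0]$ of $\HomW(E'',E')$. Hence
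$\St_j$ is smooth, and restriction along the section given by the
direct sum is an isomorphism $H^*(\St_j)\to H^*(\Z_j)$.

We claim that the $\St_j$ stratify $\U\setminus\Y^-$. By Proposition
\ref{schur}(i), an extension of two stable decorated bundles of equal
slope is semistable. So $\St_j$ maps to $\U$, and $E'$ is critical.
Conversely, if $E'$ is critical, then $E'$ and $E''=E/E'$ are
$\tau$-semistable, and hence stable by genericity. By Proposition
\ref{schur}(ii), every critical subbundle maps to zero in $E''$. Thus
the critical subbundle is unique, and $\coprod\St_j\to\U$ is
representable and injective on geometric points, with image
$\U\setminus\Y^-$. A tangent vector to one of its fibers is a first
order deformation of $E'$ in $E$ along which the intersections with the
$W_{v,k}$ and the $K_b$ have constant rank. This is a morphism
$E'\to E''$ of decorated bundles, so it is zero. Hence each
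$\St_j\to\U$ is unramified.

Now take a point of $\U$ over a discrete valuation ring, whose generic
point comes from $\St_j$. Extend the generic critical subbundle to a
subsheaf $A$ with flat quotient. Then $A$ is locally free, and on the
special fiber $A_0\to E_0$ is injective. The filtrations and the
subspaces $K_b$ of the generic fiber extend to $A$, because flag
varieties are proper. This makes $A_0\to E_0$ a morphism of decorated
bundles of equal slope. Since $E_0$ is semistable, Proposition
\ref{schur}(i) shows that $A_0$ is equal to its saturation, with the
induced decoration. So $A_0$ is critical. The special point lies in
$\St_i$ for some $i\leq j$, by our numbering, and if $i=j$ the whole
family lifts to $\St_j$.

It follows that the union of the images of $\St_1,\dots,\St_j$ is
closed. Let $\U_j$ be its complement, so that $\U_0=\U$ and
$\U_l=\Y^-$. It also follows that $\St_j\to\U_{j-1}$ is proper. Being
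injective and unramified, it is a closed immersion. This proves the
claim.

On $\Z_j$, the tangent complex of $\St_j$ is the part of nonnegative
weight of the tangent complex of $\Y$. So the normal bundle of $\St_j$
has only negative weights, and its top Chern class is not a zero
divisor. A class on $\U_{j-1}$ which vanishes on $\U_j$ is the Gysin
image of a class $\beta$ on $\St_j$. Its restriction to $\St_j$ is the
product of $\beta$ with this top Chern class. Therefore
$H^*(\U_{j-1})\to H^*(\U_j)\times H^*(\Z_j)$ is injective for every $j$.
\end{proof}

\begin{proposition}
\label{fixed}
For every $j$ the following hold.
\begin{enumerate}
\item[(i)]
If $V$ has defect $\geq z$ on $[Y/G]$, then $V_j$ has defect $\geq z$ on
$[Y_j/L]$.
\item[(ii)]
The pull-back of $T$ to $\Z_j$ is the direct sum of $T_j$ and a vector
bundle.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $c_k(V_j)$ be the last nonzero equivariant Chern class of
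$V_j$, and let $n=\rk V_j'$. In $H^*_L(Y_j)$ we have
$$
c_{k+n}(V)=c_k(V_j)\,c_n(V_j'),
$$
which is nonzero by the lemma of Atiyah and Bott. Hence
$k+n\leq\rk V-z$, that is, $k\leq\rk V_j-z$.

(ii) The part of weight zero of $T$ is $T_j$. The remaining summand is
the cone $N$ of
$$
R\Gamma(\HomW(E',E''))\oplus R\Gamma(\HomW(E'',E'))\to V_j'.
$$
Its fibers have cohomology only in degrees $-1$ and $0$. An element of
pure weight in degree $-1$ is a filtered homomorphism $E'\to E''$ or
$E''\to E'$ whose image in $V_y$ is zero. By Definition
\ref{datum}(iii) it fixes $y$ infinitesimally, so it preserves each
subspace $K_b=K_b'\oplus K_b''$. Thus it is a morphism of decorated
bundles, and it vanishes by Proposition \ref{schur}(ii). A perfect
complex whose fibers have cohomology only in degree $0$ is a vector
bundle.
\end{proof}

\begin{corollary}
\label{all}
Assume $(N_{g_v})$ for all $v$. Consider a datum such that $V$ has
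defect $\geq z$ on $[Y/G]$. Then $T$ has defect $\geq z+z_0$ on
$\Y(\tau_1,\dots,\tau_s)$ for all $I_a$-generic parameters $\tau_a$.
\end{corollary}

\begin{proof}
We argue by descending induction on $s\leq|\Lambda|$. By Proposition
\ref{start} the assertion holds for one choice of parameters. Any other
choice is reached by moving one $\tau_a$ at a time across finitely many
$I_a$-walls, one wall at a time. If $s=|\Lambda|$ there are no such
walls. In general it suffices to pass from $\Y^-$ to $\Y^+$ in the
situation above.

By Proposition \ref{fixed}(i) and the induction hypothesis, $T_j$ has
defect $\geq z+z_0$ on $\Z_j$. By Proposition \ref{fixed}(ii), so has
$T$. If the same bound holds on $\Y^-$, then it holds on $\U$ by
Proposition \ref{inject}, and hence on the open substack $\Y^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Assume first that $(N_{g_v})$ holds for all $v$. Consider the datum with
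$s=1$, with $Y=(\KGL_r)^\delta$, and with $V$ the logarithmic tangent
bundle of $Y$. The infinitesimal action factors through $V$, which
gives condition (iii) of Definition \ref{datum}. By Example \ref{kgl}
we may take $z=r\delta$, so that $z+z_0=r(g-1)$.

Let $\tau^0=(1,w)$ with $w_{v,k}=\theta_v$. The saturated subsheaves of
$\F$ are the sheaves $\F'=\F\cap\nu_*E'$, where $E'$ is a subbundle of
$E$, and $\chi(\F')=\chi(E')-\sum_b\codim K_b'$. So (semi)stability of
$\F$ is $\tau^0$-(semi)stability of $E$. Let $\tau$ be a
$\Lambda$-generic parameter close to $\tau^0$. By \eqref{near} and our
assumption on the polarization, $\Y(\tau)$ is the full preimage of
$\K^s$. Thus $\rho:\Y(\tau)\to\K^s$ is a fibration whose fiber is a
product of complete flag varieties, of dimension $n$ say.

Let $T_0$ be the logarithmic tangent complex of $\K^s$. It has rank
$r^2(g-1)$, and its Chern classes are those of $T_{\Mt}(-\log\Dt)$. We
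may assume that $\Mt$ is not empty. Let $c_k(T_0)$ be the last nonzero
Chern class. Since $c(T)=\rho^*c(T_0)\,c(T_\rho)$, we have
$$
\rho_*c_{k+n}(T)=c_k(T_0)\,\rho_*c_n(T_\rho)\neq0,
$$
because the fiber has nonzero Euler number. Corollary \ref{all} gives
$k+n\leq r^2(g-1)+n-r(g-1)$. This is the required bound
$k\leq r(r-1)(g-1)$.

It remains to prove $(N_\gamma)$, which we do by induction on $\gamma$.
In genus $0$ the only stable bundles are line bundles. In genus $1$ the
moduli space is an elliptic curve \cite{At}. So $(N_0)$ and $(N_1)$
hold. Let $\gamma\geq2$. By what we have just shown, $(N_{\gamma-1})$
implies the theorem for irreducible one-nodal curves of genus $\gamma$,
in every rank. Corollary \ref{cor1} then yields $(N_\gamma)$.
\end{proof}

\section{Proof of the theorem for arbitrary degree}
\label{degree}

We return to the notation of Definition \ref{def eps} and fix a point
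$x$ of the curve. For $m\geq1$ put $r=mr_0$. Let $R_m$ be the moduli
space of semistable bundles $E$ of rank $r$ and degree $md_0$ with a
complete flag in $E_x$, such that the line of the flag lies in no
proper subbundle of slope $d_0/r_0$. This condition is stability, and
also semistability, for the weights $w=(\eta,0,\dots,0)$ with $\eta>0$
small. By \eqref{near} it is stability for all nearby generic weights.
Hence $R_m$ is a smooth projective variety \cite{MS}, with a morphism
$\pi_m:R_m\to M_m$. Put
$$
\Phi_m=\frac1{(r-1)!}\,\pi_{m*}\one_{R_m},
\qquad
\Phi=1+\sum_{m\geq1}\Phi_m .
$$

\begin{proposition}
\label{parabolic}
We have $\ord(\Phi_m)>mr_0(g-1)$.
\end{proposition}

\begin{proof}
Apply Corollary \ref{all} with no nodes, $s=1$, $Y$ a point and $V=0$.
(This case is also contained in \cite{TW}.) The complex $T$ has rank
$\dim R_m-1$. So $c_i(T_{R_m})=0$ whenever $\dim R_m-i\leq r(g-1)$. The
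assertion follows by taking the direct image under $\pi_m$.
\end{proof}

\begin{proposition}
\label{equation}
In the ring of power series in the variables $t_E$ we have
$$
\log\Phi=\sum_{m\geq1}mr_0\,\epsilon_m\,\Phi^{mr_0(g-1)}.
$$
\end{proposition}

\begin{proof}
It suffices to check the identity after setting all variables equal to
zero, except the variables $t_1,\dots,t_n$ of finitely many stable
bundles $E_1,\dots,E_n$. Let $r_i=\rk E_i$. By Riemann--Roch,
$$
a_{ij}:=\dim\Ext^1(E_i,E_j)=\delta_{ij}+r_ir_j(g-1).
$$
Let $\A$ be the category of semistable bundles whose stable factors are
among the $E_i$. It is a hereditary abelian category of finite length.
By Gabriel's theorem (\cite{Ga}, cf.\ \cite{MR}) it is equivalent to
the category of finite-dimensional nilpotent representations of the
quiver with $a_{ij}$ arrows from $i$ to $j$.

Let $\A_N$ be the subcategory of representations killed by the paths of
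length $N$. It contains all objects of length at most $N$. The
projective cover $P_i^N$ of $E_i$ in $\A_N$ is spanned by the paths of
length less than $N$ which start at $i$. Its unique maximal subobject
is $\bigoplus_j(P_j^{N-1})^{\oplus a_{ij}}$.

For $A\in\A$, the quotients of $A$ in $\A$ with $m_i$ factors $E_i$
form a constructible subset of a Quot scheme. Let $Q(A)$ be the
polynomial whose coefficient of $\prod t_i^{m_i}$ is the Euler number of
this set. Scaling one summand and passing to the fixed points gives
$Q(A\oplus A')=Q(A)Q(A')$. Every proper subobject of $P_i^N$ lies in the
maximal one, so
$$
Q(P_i^N)=1+t_i\prod_jQ(P_j^{N-1})^{a_{ij}}.
$$
This recursion shows that $Q(P_i^N)$ converges coefficientwise, as
$N\to\infty$, to a series $Q_i$ with
\begin{equation}
\label{recursion}
Q_i=1+t_i\prod_jQ_j^{a_{ij}}.
\end{equation}

We claim that $\Phi=\prod_iQ_i^{r_i}$. The functor $E\mapsto E_x$ is
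exact on $\A_N$, which is the category of finite-dimensional modules
over a finite-dimensional algebra. It is therefore represented by a
projective object. Evaluating on the $E_i$ shows that this object is
$P=\bigoplus_i(P_i^N)^{\oplus r_i}$. A vector $e\in E_x$ lies in no
proper subbundle of the same slope if and only if the corresponding map
$P\to E$ is surjective. Since scalars are automorphisms of $E$, the
isomorphism classes of such pairs $(E,\C e)$ correspond bijectively to
the nonzero quotients of $P$, and the pairs have only scalar
automorphisms.

Fix a point of $M_m$ with at most $N$ stable factors, all among the
$E_i$. Over the set of quotients of $P$ with these factors, consider the
bundle of complete flags in $E_x/\C e$. It maps bijectively onto the
fiber of $\pi_m$, and its own fibers have Euler number $(r-1)!$. So
$\Phi$ and $Q(P)$ agree in degrees at most $N$, which proves the claim.

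Now \eqref{recursion} reads $Q_i=1+t_iQ_i\Phi^{r_i(g-1)}$. Hence
$$
\log\Phi=-\sum_ir_i\log\bigl(1-t_i\Phi^{r_i(g-1)}\bigr)
=\sum_i\sum_{k\geq1}kr_i\,\frac{t_i^k}{k^2}\,\Phi^{kr_i(g-1)}.
$$
The sum of the terms $t_i^k/k^2$ with $kr_i=mr_0$ is $\epsilon_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Call a constructible function on $M_m$, $m\geq1$, \emph{small} if its
order is larger than $mr_0(g-1)$. Linear combinations of small
functions are small, and so are their products, by \eqref{ord}. The
$\Phi_m$ are small by Proposition \ref{parabolic}. The component on
$M_m$ of the identity in Proposition \ref{equation} expresses
$mr_0\epsilon_m$ as a polynomial without constant term in
$\Phi_1,\dots,\Phi_m$ and $\epsilon_1,\dots,\epsilon_{m-1}$. By
induction on $m$, every $\epsilon_m$ is small.
\end{proof}

\begin{thebibliography}{FST}

\bibitem[Al]{Al}
P. Aluffi:
Differential forms with logarithmic poles and
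Chern--Schwartz--MacPherson classes of singular varieties.
C. R. Acad. Sci. Paris S\'er. I 329 (1999), 619--624.

\bibitem[At]{At}
M. F. Atiyah:
Vector bundles over an elliptic curve.
Proc. London Math. Soc. 7 (1957), 414--452.

\bibitem[AB]{AB}
M. F. Atiyah and R. Bott:
The Yang--Mills equations over Riemann surfaces.
Philos. Trans. Roy. Soc. London Ser. A 308 (1983), 523--615.

\bibitem[Bh]{Bh}
U. Bhosle:
Generalised parabolic bundles and applications to torsionfree sheaves
on nodal curves.
Ark. Mat. 30 (1992), 187--215.

\bibitem[BB]{BB}
A. Bia{\l}ynicki-Birula:
Some theorems on actions of algebraic groups.
Ann. of Math. 98 (1973), 480--497.

\bibitem[BK]{BK}
M. Brion and I. Kausz:
Vanishing of top equivariant Chern classes of regular embeddings.
arXiv:math/0503196.

\bibitem[D]{D}
P. Deligne:
Th\'eorie de Hodge III.
Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem[EK]{EK}
R. Earl and F. Kirwan:
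The Pontryagin rings of moduli spaces of arbitrary rank holomorphic
bundles over a Riemann surface.
J. London Math. Soc. 60 (1999), 835--846.

\bibitem[FST]{FST}
C. Felisetti, A. Szenes and O. Trapeznikova:
Parabolic bundles and the intersection cohomology of moduli spaces of
vector bundles on curves.
arXiv:2502.20327.

\bibitem[Ga]{Ga}
P. Gabriel:
Indecomposable representations II.
Symposia Mathematica XI, Academic Press, 1973, 81--104.

\bibitem[G]{G}
D. Gieseker:
A degeneration of the moduli space of stable bundles.
J. Differential Geom. 19 (1984), 173--206.

\bibitem[JS]{JS}
D. Joyce and Y. Song:
A theory of generalized Donaldson--Thomas invariants.
Mem. Amer. Math. Soc. 217 (2012).

\bibitem[K1]{K1}
I. Kausz:
A modular compactification of the general linear group.
Doc. Math. 5 (2000), 553--594.

\bibitem[K2]{K2}
I. Kausz:
A Gieseker type degeneration of moduli stacks of vector bundles on
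curves.
Trans. Amer. Math. Soc. 357 (2005), 4897--4955.

\bibitem[KL]{KL}
Y.-H. Kiem and J. Li:
Vanishing of the top Chern classes of the moduli of vector bundles.
arXiv:math/0403033.

\bibitem[Ma]{Ma}
R. MacPherson:
Chern classes for singular algebraic varieties.
Ann. of Math. 100 (1974), 423--432.

\bibitem[MS]{MS}
V. B. Mehta and C. S. Seshadri:
Moduli of vector bundles on curves with parabolic structures.
Math. Ann. 248 (1980), 205--239.

\bibitem[Moc]{Moc}
T. Mochizuki:
Donaldson type invariants for algebraic surfaces.
Lecture Notes in Math. 1972, Springer, 2009.

\bibitem[Mor]{Mor}
M. Moreira:
On the intersection theory of moduli spaces of parabolic bundles.
Preprint, 2025.

\bibitem[MR]{MR}
S. Mozgovoy and M. Reineke:
Intersection cohomology of moduli spaces of vector bundles over curves.
arXiv:1512.04076.

\bibitem[NS]{NS}
D. S. Nagaraj and C. S. Seshadri:
Degenerations of the moduli spaces of vector bundles on curves II.
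Proc. Indian Acad. Sci. Math. Sci. 109 (1999), 165--201.

\bibitem[R]{R}
M. Reineke:
Cohomology of non-commutative Hilbert schemes.
arXiv:math/0306185.

\bibitem[TW]{TW}
C. Teleman and C. T. Woodward:
The index formula for the moduli of $G$-bundles on a curve.
Ann. of Math. 170 (2009), 495--527.

\end{thebibliography}
\end{document}
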